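# Class-adjusted network and density estimation for high-dimensional mixtures of Ising models

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that a mixture of a fixed number of bounded-degree Ising models can be learned in polynomial time at any temperature. Each component has its own unknown graph. The method has three steps: (i) removal of all but one latent class from the sample moments by an annihilating filter, (ii) estimation of the remaining class from sparse estimating equations in the adjusted moments, and (iii) selection among the resulting candidates. If every two components differ at a sufficiently large constant number of the $p$ sites, all component networks are recovered from $O(\log p)$ observations. With no condition on the weights or on how the components differ, the method uses polynomially many observations and returns a mixture from the same family that is close to the truth in total variation. No partition function is evaluated. The main tool is a Poincaré inequality for linear combinations of Ising measures, whose constant is polynomial in $p$ however slowly the Glauber dynamics mixes.

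## 1 Introduction

Ising models are the standard description of a network of binary variables. When the graph has bounded degree, it can be learned in polynomial time from $O(\log p)$ observations at any temperature (Bresler et al., 2013; Bresler, 2015; Vuffray et al., 2016; Klivans and Meka, 2017). These guarantees concern a homogeneous population. An unrecorded class label, such as a regime or a subpopulation, ties together all the variables it affects, and the observed law is then no longer a sparse graphical model.

For Gaussian data, Chandrasekaran et al. (2012a) handle latent variables through a sparse plus low-rank precision matrix. Wainwright (2012) and Chandrasekaran et al. (2012b) ask for a counterpart for discrete variables. Existing answers take the latent variables to be conditionally Gaussian (Nussbaum and Giesen, 2019), or restrict the signs and degrees of the hidden units (Bresler et al., 2019; Goel, 2020).

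A finite latent class with unrestricted effects gives a mixture of graphical models, as in Meilă and Jordan (2000). Without edges, such mixtures can be learned in polynomial time with no separation condition (Freund and Mansour, 1999; Feldman et al., 2008; Chen and Moitra, 2019). With edges, the available guarantees need more structure. Anandkumar et al. (2012) require a variable that is isolated in every component, together with rank conditions. Gordon et al. (2023) require a known graph and separated components, and Mazaheri et al. (2023) recover a common directed graph under genericity conditions. As far as we know, polynomial-time learning of bounded-degree Ising mixtures without such conditions has remained open even for two components.

We solve this problem for every fixed number of components, starting from an idea of Barigozzi, Cho and Owens (2022). To recover a sparse vector autoregression hidden by common factors, they do not estimate the latent process at all. They remove the factors from the sample *moments*, pass the adjusted moments to a sparse estimating equation, and obtain deterministic guarantees on one event that controls the moments in sup-norm. This suits mixtures, because the class of an individual observation may be unrecoverable while the moments of each class are not.

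Our contributions are as follows.

(a) If every two components differ at a large enough constant number of sites, we estimate all couplings and fields at the rate $\sqrt{\log(p)/n}$ in polynomial time, and so recover every component graph (Theorem 3.3 and Corollary 3.4).

(b) Without any separation or lower bound on the weights, we learn the mixture in total variation with polynomial time and sample size (Theorem 4.4). The output is itself a mixture from the model class.

(c) We prove a Poincaré inequality for linear combinations of Ising measures at any temperature, and deduce that such a combination is controlled by its marginals of bounded order (Propositions 4.1 and 4.2).

A latent class need not produce diverging eigenvalues, so we replace the principal component step of Barigozzi et al. by an annihilating filter in the manner of Prony's method. Several ingredients have precedents. Anandkumar et al. (2012) and Gordon et al. (2023) condition on neighbourhoods to obtain mixtures of product measures. Liu and Moitra (2018) and Chen and Moitra (2019) cancel components with test functions, and Proposition 4.2 is an Ising analogue of the latter's low-degree identifiability result. Feldman et al. (2008) generate a list of candidates and choose among them by likelihood. That last step is unavailable here, since Ising partition functions are NP-hard to approximate at low temperature (Sly and Sun, 2014). Contribution (c) is what replaces it.

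Section 2 describes the model. Sections 3 and 4 treat network and density estimation, respectively, and Section 5 concludes. All proofs are in the Appendix.

**Notations.** Let $V=\{1,\dots,p\}$ with $p\ge2$. For $x\in\{\pm1\}^V$, we write $x^i$ for $x$ with coordinate $i$ flipped, and $f^i(x)=f(x^i)$. A *subcube* is a set $S=\{x:x_B=b\}$. It *fixes* the sites in $B$ and has *order* $|B|$. For a signed measure $\nu$, put $\nu[g]=\sum_x g(x)\nu(x)$ and
$$|\nu|_1=\sum_x|\nu(x)|,\qquad |\nu|_{(m)}=\max\{|\nu(S)|: S\text{ is a subcube of order at most }m\}.$$
Unless stated otherwise, $C$ denotes a constant depending only on the quantities $k,d,\lambda$ below, whose value may change between occurrences. All constants are computable from the proofs. Running times count arithmetic operations and evaluations of $\exp$, up to such constant factors.

## 2 Mixture of sparse Ising models

A parameter $\theta=(J,h)$ consists of a symmetric matrix $J$ with zero diagonal and a vector $h$. It defines
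$$H_\theta(x)=\sum_{i<j}J_{ij}x_ix_j+\sum_ih_ix_i,\qquad P_\theta(x)\propto e^{H_\theta(x)}.$$
The neighbours of $i$ are the sites $j$ with $J_{ij}\ne0$. The local field at $i$ is $\theta_i(x)=h_i+\sum_jJ_{ij}x_j$, and we set
$$|\theta|_i=\max_x|\theta_i(x)|=|h_i|+\sum_j|J_{ij}|,\qquad \|\theta\|=\max_i|\theta|_i .$$
For $d\ge1$ and $\lambda>0$, let $\Theta$ be the set of parameters with $\|\theta\|\le\lambda$ and at most $d$ neighbours per site. We use the same symbol on subsets of $V$.

**Assumption 2.1.** *The observations are $n$ independent draws from $P=\sum_{c=1}^k\pi_cP_c$, where $P_c=P_{\theta^c}$, $\theta^c\in\Theta$ and $\pi$ is a probability vector. The values $k,d,\lambda$ are known.*

The constant $\lambda$ is arbitrary, so no decay of correlations is assumed. Density estimation needs only Assumption 2.1, under which $k$ may be an upper bound on the number of components. Network estimation also needs the components to be identifiable.

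**Assumption 2.2.** *There are known $\pi_0,\delta\in(0,1]$ such that $\pi_c\ge\pi_0$ for all $c$, and for all $c\ne l$ at least $N_0=20k^3d^2$ sites $i$ satisfy $|\theta^c-\theta^l|_i\ge\delta$.*

*Remark 2.1.* Some lower bound on the number of such sites is necessary. The equal mixture of the product measures with fields $\pm(h,h,0,\dots,0)$ is also an Ising model with one edge. On the other hand, $N_0$ does not grow with $p$. Two components that differ at exactly $N_0$ sites have a bounded density ratio, so Assumption 2.2 does not allow the observations to be clustered.

*Remark 2.2.* The model includes Boltzmann machines with $r$ binary hidden units, with $k=2^r$. The hidden units may interact arbitrarily and may be attached to any number of observed sites. It suffices that the observed graph has degree at most $d$, and that the absolute field and couplings at each observed site sum to at most $\lambda$.

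Put $\beta=(1+e^{2\lambda})^{-1}$ and $\kappa=\cosh^{-2}\lambda$. The following facts hold for $\theta,\theta'\in\Theta$.

- **(F1)** $\mathsf E_\theta(X_i\mid X_{-i})=\tanh\theta_i(X)$ and $P_\theta(x^i)\le e^{2\lambda}P_\theta(x)$. A subcube of order $m$ has probability at least $\beta^m$.
- **(F2)** Conditioning $P_\theta$ on a subcube gives an Ising measure on the remaining sites, with parameter in $\Theta$.
- **(F3)** $\kappa|a-b|\le|\tanh a-\tanh b|\le|a-b|$ for $a,b\in[-\lambda,\lambda]$.
- **(F4)** $|P_\theta-P_{\theta'}|_1\le2p\|\theta-\theta'\|$.

For (F4), differentiate along the segment from $\theta$ to $\theta'$ and use $|H_\gamma|\le p\|\gamma\|$.

## 3 Network estimation

Let $\widehat P$ be the empirical measure and set $m=5k^2d$. The tuning parameters are a resolution $\tau\in(0,1]$ and a mass level $\rho\in(0,1]$. Put $\zeta_0=8^{-k-1}\rho\tau$.

### 3.1 Step 1: Class adjustment via annihilating filters

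Suppose that a subcube $S$ fixes the neighbours of $i$ in component $l$, and that $z$ is the conditional mean of $X_i$ on $S$ in that component. Multiplying by $\mathbb I_S\,(x_i-z)$ then removes component $l$ from every moment that does not otherwise involve site $i$. We use products of such factors.

A *filter* is a function
$$F(x)=\mathbb I\{x_B=b\}\prod_{s=1}^t(x_{i_s}-z_s),\qquad 0\le t\le k-1,\quad z_s\in[-1,1],$$
where $A=\{i_1,\dots,i_t\}$ consists of distinct sites outside $B$, and $U=A\cup B$ has at most $k^2d$ elements. The sites in $W=V\setminus U$ are called *free*. Let $u\in\{\pm1\}^U$ equal $b$ on $B$ and $+1$ on $A$. The filtered version of $P$ is the signed measure
$$P^F(y)=\sum_{x_U}F(x_U)P(x_U,y),\qquad y\in\{\pm1\}^W,$$
whose total mass is $P[F]$.

Step 1 runs through all filters with $z_s\in\zeta_0\mathbb Z$ and retains those with $|\widehat P[F]|\ge\rho/2$. For each of them, the *adjusted moments* are the moments of $\widehat\nu_F=\widehat P^F/\widehat P[F]$.

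### 3.2 Step 2: Estimation of the Ising parameters

By (F1), the residual $x_j-\tanh\theta_j(x)$ is orthogonal under $P_\theta$ to every function of the other sites. These relations play the role of the Yule-Walker equations. For a signed measure $\nu$ on $\{\pm1\}^W$ and $j\in W$, define
$$\operatorname{def}_j(\nu,\vartheta)=\max_S\big|\nu\big[(y_j-\tanh\vartheta_j(u,y))\,\mathbb I_S\big]\big|,$$
where $S$ ranges over subcubes of $\{\pm1\}^W$ of order at most $m$ that do not fix $j$. This defect depends on $\vartheta$ only through its $j$-th row $(h_j,J_{j\cdot})$.

Call a row *admissible* if its entries lie in $\tau\mathbb Z$, it has at most $d$ non-zero couplings, and its $\ell_1$-norm is at most $\lambda$. For every retained filter, and every assignment of admissible rows to the sites in $U$, do the following.

1. For each $j\in W$, minimise $\operatorname{def}_j(\widehat\nu_F,\cdot)$ over the admissible rows whose couplings to $U$ agree with the assignment. Discard the assignment if there is no such row.
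2. For each pair of sites, keep the one of the two proposed couplings with the smaller modulus, as in Cai et al. (2011).

The result is a parameter $\vartheta\in\Theta$. We collect all pairs $(\vartheta,F)$ in a list $\mathcal L$. Counting filters and assignments gives $|\mathcal L|\le C\rho^{-k}(p/\tau)^{O(k^2d^2)}$.

### 3.3 Step 3: Selection of the components

A product of one residual from each component annihilates the whole mixture. For a tuple $(\vartheta^1,\dots,\vartheta^k)$ of parameters from $\mathcal L$, let
$$\widehat T=\max\Big|\widehat P\Big[\mathbb I_S\prod_{l=1}^k\big(x_{i_l}-\tanh\vartheta^l_{i_l}(x)\big)\Big]\Big|.\tag{1}$$
The maximum is over distinct sites $i_1,\dots,i_k$ and subcubes $S$ of order at most $m$. Each $S$ must fix the $\vartheta^l$-neighbours of $i_l$ for every $l$, and none of $i_1,\dots,i_k$. The estimator $(\widehat\theta^1,\dots,\widehat\theta^k)$ is a tuple minimising $\widehat T$.

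### 3.4 Theoretical properties

All statistics used in this paper are linear combinations, or ratios of linear combinations, of frequencies of subcubes of order at most $m_*=8k^2d^2$. For $\alpha\in(0,1)$, define
$$\mathcal E_{n,p}=\{|\widehat P-P|_{(m_*)}\le\zeta_{n,p}\},\qquad \zeta_{n,p}=\sqrt{\frac{m_*\log(3p)+\log(2/\alpha)}{2n}} .$$
There are at most $(3p)^{m_*}$ such subcubes, so Hoeffding's inequality gives $\mathsf P(\mathcal E_{n,p})\ge1-\alpha$. The remaining arguments are deterministic.

#### 3.4.1 Class adjustment

We say that $F$ *isolates component $c$ at level $(\rho,\tau)$* if $|P[F]|\ge\rho$ and $\nu=P^F/P[F]$ is a mixture of Ising measures from $\Theta$ satisfying
$$\big|\mathsf E_\nu(Y_j\mid Y_{-j})-\tanh\theta^c_j(u,Y)\big|\le\tau\qquad\text{for all }j\in W.\tag{2}$$

**Proposition 3.1.** *Let Assumption 2.1 hold.*

*(i) For every $\tau\in(0,1]$ and every $c$ with $\pi_c>0$, some filter isolates $c$ at level $(\pi_c\beta^{k^2d}\tau^{k-1},\tau)$.*

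*(ii) If Assumption 2.2 also holds, every component is isolated by some filter at level $(\rho_0,0)$, where $\rho_0=\pi_0\beta^{k^2d}(\kappa\delta/2)^{k-1}$.*

In part (i), components that are very close to $c$ need not be removed. The proof always cancels the largest remaining discrepancy, which keeps their weights non-negative.

#### 3.4.2 Estimation of the Ising parameters

**Proposition 3.2.** *Let Assumption 2.1 hold and $\zeta_{n,p}\le\zeta_0$. Suppose that some filter isolates component $c$ at level $(\rho,\tau)$. Then, on $\mathcal E_{n,p}$, the list $\mathcal L$ contains a pair $(\vartheta,F)$ with*
$$\|\vartheta-\theta^c\|\le C_0\tau\quad\text{and}\quad\max_{j\in W}\operatorname{def}_j(\widehat\nu_F,\vartheta)\le C_0\tau,$$
*where $C_0$ depends only on $k,d,\lambda$.*

#### 3.4.3 Selection and network recovery

**Theorem 3.3.** *Let Assumptions 2.1 and 2.2 hold, and set $\rho=\rho_0$ and $\tau=8^{k+1}\zeta_{n,p}/\rho_0$. There is a constant $C_1$ depending only on $k,d,\lambda,\pi_0,\delta$ such that, if $n\ge C_1\log(p/\alpha)$, then on $\mathcal E_{n,p}$ and after relabelling,*
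$$\max_{1\le c\le k}\|\widehat\theta^c-\theta^c\|\le\mathfrak t:=C_1\sqrt{\frac{\log(p/\alpha)}{n}}.$$
*The estimator is computed in time $(np)^{O(k^3d^2)}$.*

**Corollary 3.4.** *Suppose in addition that every non-zero coupling has modulus greater than $2\mathfrak t$. On $\mathcal E_{n,p}$, thresholding the estimated couplings at $\mathfrak t$ recovers all $k$ graphs and the signs of their edges.*

The corollary is immediate from the theorem. A sample size of order $\log p$ is necessary already for $k=1$ (Santhanam and Wainwright, 2012).

## 4 Density estimation

### 4.1 Estimation without the partition function

We now drop Assumption 2.2 and run Steps 1 and 2 with $\rho=\beta^{k^2d}\tau^k$. We would like to choose candidates whose mixture matches the empirical marginals, but the marginals of a candidate cannot be computed efficiently from its parameters. We read them off the adjusted moments instead.

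Call $(\vartheta,F)\in\mathcal L$ *certified* if $\max_{j\in W}\operatorname{def}_j(\widehat\nu_F,\vartheta)\le C_0\tau$. For a subcube $S\subset\{\pm1\}^V$ of order at most $m$, put
$$\Omega_S(y)=\sum_{x_U}\mathbb I_S(x_U,y)\,e^{H_\vartheta(x_U,y)-H_\vartheta(u,y)},\qquad \widehat Q_{\vartheta,F}(S)=\frac{\widehat\nu_F[\Omega_S]}{\widehat\nu_F[\Omega]},$$
where $\Omega$ denotes $\Omega_S$ for the whole cube. Each $\Omega_S$ depends on at most $k^2d^2+m$ sites. A pair with a zero denominator is discarded.

Choose $k$ certified pairs, with repetitions allowed, and a probability vector $w$ to minimise
$$\max_{S\text{ of order}\le m}\Big|\widehat P(S)-\sum_{l=1}^kw_l\,\widehat Q_{\vartheta^l,F^l}(S)\Big|.\tag{3}$$
For each choice of pairs this is a linear program in $k+1$ variables. The estimator is $\widetilde P=\sum_lw_lP_{\vartheta^l}$.

### 4.2 Theoretical properties

The difficulty is to show that a small defect forces the adjusted moments to be those of the candidate. At low temperature this fails for general measures, because reweighting the phases of an Ising model barely changes its conditional distributions. It does hold for linear combinations of boundedly many Ising measures.

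For an Ising measure $Q=P_\vartheta$ and a signed measure $\nu$ on the same sites, define a signed measure on the sites other than $i$ by
$$R_i\nu(y)=\sum_{x_i=\pm1}\big(x_i-\tanh\vartheta_i(y)\big)\,\nu(x_i,y).$$
In the next two propositions there are at most $p$ sites, all Ising measures have parameters in $\Theta$, and $C$ depends only on $K,m_0,d,\lambda$.

**Proposition 4.1.** *Suppose that the restriction of $\nu$ to some subcube of order at most $m_0$ is a real linear combination of $K$ Ising measures. Then, for every Ising measure $Q$,*
$$\big|\nu-\nu[1]\,Q\big|_1\le Cp^{K}\max_i|R_i\nu|_1 .$$

**Proposition 4.2.** *If $\nu$ is a real linear combination of $K$ Ising measures, then $|\nu|_1\le Cp^{K^2}|\nu|_{(K^2d)}$.*

Neither bound depends on the size of the coefficients or on the distances between the measures. This is why no separation is needed in what follows.

**Proposition 4.3.** *Let Assumption 2.1 hold and $\zeta_{n,p}\le\zeta_0$, and suppose that $p^{2k^2}\tau$ is below a sufficiently small constant. On $\mathcal E_{n,p}$, every certified pair satisfies*
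$$\max_{S\text{ of order}\le m}\big|\widehat Q_{\vartheta,F}(S)-P_\vartheta(S)\big|\le Cp^{2k^2}\tau .$$

**Theorem 4.4.** *Let Assumption 2.1 hold and $\epsilon,\alpha\in(0,1)$. There are constants $C_2,C_3$ depending only on $k,d,\lambda$ such that, if*
$$\tau=\frac{\epsilon}{C_2\,p^{6k^2}}\qquad\text{and}\qquad n\ge C_3\Big(\frac{p^{6k^2}}{\epsilon}\Big)^{2k+2}\log\frac p\alpha,$$
*then $|\widetilde P-P|_1\le\epsilon$ with probability at least $1-\alpha$. The estimator is a mixture of $k$ Ising models from $\Theta$, and is computed in time $n\,(p/\epsilon)^{O(k^5d^2)}$.*

*Remark 4.1.* One should expect the exponent of $p$ in the running time to grow with $k$. A noisy parity on $t$ sites is a mixture of $2^{t-1}$ product measures with bounded fields; see Feldman et al. (2008) and Chen and Moitra (2019) for hardness evidence of this kind.

## 5 Conclusions

Adjusting moments for a latent variable, without estimating that variable, yields a polynomial-time algorithm for mixtures of bounded-degree Ising models at any temperature. Density estimation requires no separation. Network estimation needs only a constant number of distinguishing sites and a logarithmic sample size.

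The exponents are large, and the algorithms establish tractability without being practical. We do not claim that the sample size in Theorem 4.4 or the value of $N_0$ is optimal. The proofs also use bounded degree in an essential way, and it remains open whether a bound on $\|\theta^c\|$ alone suffices.

## Appendix A Proofs

### A.1 Results in Section 3.4

#### A.1.1 Proof of Proposition 3.1

Write $\mu_i^l(x)=\tanh\theta_i^l(x)$. Let $G$ be the union of the $k$ component graphs, which has degree at most $kd$. We build $F$ one factor at a time, keeping all $G$-neighbours of $A$ inside $B$.

Given $x_B=b$, the sites of $A$ are then independent of each other and of $X_W$ in every component. Hence
$$P^F=\sum_{l=1}^k\pi_l\,P_l(x_B=b)\prod_{s=1}^t\big(\mu^l_{i_s}(b)-z_s\big)\;P_l(\,\cdot\mid x_B=b),\tag{4}$$
where the last factor is the conditional law of $X_W$. Call $l$ *alive* if its product in (4) is non-zero.

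(i) Start with $A=B=\emptyset$. At each stage, maximise $|\mu_i^c(x)-\mu_i^l(x)|$ over alive $l$, free $i$, and $x$ with $x_B=b$. Stop if there is no free site or the maximum is at most $\tau$.

Otherwise, let $(l^*,i,x^*)$ attain the maximum, and put
$$z=\mu_i^{l^*}(x^*),\qquad \Delta=\mu_i^c(x^*)-z .$$
Add $i$ to $A$ with the factor $x_i-z$. Add the free $G$-neighbours of $i$ to $B$, with their values taken from $x^*$. No neighbour of $i$ was already in $A$, because $i\notin B$. So the condition on $A$ and $B$ is preserved.

By maximality, every alive $l$ satisfies
$$\frac{\mu_i^l(x^*)-z}{\Delta}=1-\frac{\mu_i^c(x^*)-\mu_i^l(x^*)}{\Delta}\in[0,2].$$
This ratio equals $1$ for $l=c$ and $0$ for $l=l^*$. Thus $c$ stays alive and another component is removed at each stage. The procedure stops after $t\le k-1$ stages, with $|U|\le(k-1)(kd+1)\le k^2d$.

Divide (4) by the product of the $t$ values of $\Delta$. All coefficients become non-negative, and that of $c$ becomes $\pi_cP_c(x_B=b)$. Since each $|\Delta|>\tau$, (F1) gives
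$$|P[F]|\ge\pi_c\beta^{k^2d}\tau^{k-1}.$$
Moreover, $\nu=P^F/P[F]$ is a mixture of the conditional laws of the alive components. Its one-site conditional means are convex combinations of theirs, so (2) follows from the stopping rule.

(ii) Run the procedure with $\kappa\delta/2$ in place of $\tau$, and suppose that some $l\ne c$ is alive at the end. At most $|U|(1+2d)\le3k^2d^2<N_0$ sites lie in $U$ or are adjacent to $U$ under $\theta^c$ or $\theta^l$. Hence some other site $i$ has $|\theta^c-\theta^l|_i\ge\delta$.

By (F3), some $x$ with $x_B=b$ then has $|\mu_i^c(x)-\mu_i^l(x)|\ge\kappa\delta$, which contradicts the stopping rule. So only $c$ is alive, and (2) holds with zero on the right. ∎

#### A.1.2 Proof of Proposition 3.2

Put $m'=7k^2d^2$, so that $m'+k^2d\le m_*$ and $m+d+1\le m'$. A filter is a combination of at most $2^k$ indicators of subcubes, with coefficients bounded by $2^k$. On $\mathcal E_{n,p}$, every filter therefore satisfies
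$$|\widehat P^F-P^F|_{(m')}\le4^k\zeta_0.\tag{5}$$
Splitting $S$ according to the values of site $j$ and its neighbours also gives
$$|\operatorname{def}_j(\nu,\vartheta)-\operatorname{def}_j(\nu',\vartheta)|\le2^{d+2}|\nu-\nu'|_{(m')}\tag{6}$$
for every row with at most $d$ non-zero couplings.

Let $F^*$ isolate $c$, and put $\nu=P^{F^*}/P[F^*]$. Obtain $F$ by rounding each $z_s$ towards zero to $\zeta_0\mathbb Z$. Then $|F-F^*|\le k2^k\zeta_0$, and by (5),
$$|\widehat P^F-P^{F^*}|_{(m')}\le(4^k+k2^k)\zeta_0\le\rho\tau/8 .$$
It follows that $F$ is retained. As $\nu$ is a probability measure, we also have
$$|\widehat\nu_F-\nu|_{(m')}\le\frac{2\,(\rho\tau/8)}{\rho/2}\le\tau.\tag{7}$$

Consider a row at $j\in W$ with at most $d$ non-zero couplings and $\ell_1$-norm at most $\lambda$. Let $e_j=\max_y|\vartheta_j(u,y)-\theta^c_j(u,y)|$. We claim that
$$\beta^{2d}(\kappa e_j-\tau)\le\operatorname{def}_j(\nu,\vartheta)\le e_j+\tau.\tag{8}$$
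The upper bound follows from (2) and (F3). For the lower bound, let $S$ fix the at most $2d$ free neighbours of $j$ in the two rows, at values attaining $e_j$. Then use (2), (F3) and $\nu(S)\ge\beta^{2d}$.

Now assign to the sites of $U$ the rows of $\theta^c$, rounded towards zero to $\tau\mathbb Z$. For $j\in W$, the rounded true row is admissible, agrees with this assignment, and has $e_j\le(d+1)\tau$. By (6)–(8), the minimised defect is at most $C\tau$. The same inequalities then show that the minimising row has $e_j\le C\tau$.

The quantity $e_j$ is the $\ell_1$-error of the couplings within $W$, plus the error of $h_j+\sum_{i\in U}J_{ji}u_i$. The couplings to $U$ have total error at most $d\tau$. Hence every row has $\ell_1$-error at most $C\tau$.

After symmetrisation each entry is still within $C\tau$ of the truth, and each row differs from the true row in at most $2d+1$ entries. Thus $\|\vartheta-\theta^c\|\le C\tau$. The bound on the defect of $\vartheta$ follows from (6)–(8). ∎

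#### A.1.3 Proof of Theorem 3.3

In this proof $C$ may also depend on $\pi_0$ and $\delta$. The choice of $\tau$ gives $\zeta_0=\zeta_{n,p}$, and $\tau$ is as small as we wish once $C_1$ is large. Let $T$ denote (1) with $P$ in place of $\widehat P$. On $\mathcal E_{n,p}$, we have $|\widehat T-T|\le4^k\zeta_{n,p}$ for every tuple.

*The selected tuple has small $T$.* By Propositions 3.1(ii) and 3.2, $\mathcal L$ contains parameters with $\|\vartheta^l-\theta^l\|\le C_0\tau$ for every $l$. Take this tuple and any test function in (1).

Under $P_l$, condition on all sites except $i_l$. The $l$-th factor has conditional mean at most $C_0\tau$ in modulus. On $S$, the other factors do not depend on $x_{i_l}$, and each is bounded by $2$. Hence $T\le2^{k-1}C_0\tau$ for this tuple, and the selected tuple has $T\le C\tau$.

*A product bound.* Let $G$ be the union of the true and the selected graphs, which has degree at most $2kd$. Call two sites *far* if their distance in $G$ is at least $3$. For a given site, at most $1+(2kd)^2\le5k^2d^2$ sites are not far from it. So any set of at least $N_0/2$ sites contains one that is far from any $2k-2$ given sites.

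Fix $c$ and pairwise far sites $i_1,\dots,i_k$. We claim that
$$\prod_{l=1}^k|\widehat\theta^l-\theta^c|_{i_l}\le C\tau.\tag{9}$$
For each $l\ne c$, choose a site $j_l$ with $|\theta^l-\theta^c|_{j_l}\ge\delta$, so that all $2k-1$ sites are pairwise far. Their $G$-neighbourhoods are disjoint and contain none of the chosen sites. Let $B$ be their union, and choose $b$ on each neighbourhood to attain the maximum defining the corresponding norm. Put
$$g=\mathbb I\{x_B=b\}\prod_{l\ne c}\big(x_{j_l}-\tanh\theta^l_{j_l}(b)\big)\prod_{l=1}^k\big(x_{i_l}-\tanh\widehat\theta^l_{i_l}(b)\big).$$

Given $x_B=b$, the chosen sites are independent in every component. So $P_l[g]=0$ for $l\ne c$, and (F1) and (F3) yield
$$|P[g]|\ge\pi_0\,\beta^{|B|}(\kappa\delta)^{k-1}\kappa^k\prod_{l=1}^k|\widehat\theta^l-\theta^c|_{i_l}.$$
On the other hand, $|B|+k-1\le m$. Splitting according to the values of the $x_{j_l}$ writes $g$ as a combination of $2^{k-1}$ test functions from (1), with coefficients bounded by $2^{k-1}$. Hence $|P[g]|\le4^kT$, which proves (9).

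*Matching.* Say that $l$ *matches* $c$ if fewer than $N_0/2$ sites have $|\widehat\theta^l-\theta^c|_i\ge\delta/2$. If $c$ had no match, we could choose pairwise far sites making every factor in (9) at least $\delta/2$. This is impossible for small $\tau$.

By Assumption 2.2 and the triangle inequality, no $l$ matches two components. Matching is therefore a bijection, and we relabel so that it is the identity.

Finally, fix $c$ and any site $i$, and set $i_c=i$. Since no $l\ne c$ matches $c$, we can choose the other $i_l$ so that all $k$ sites are pairwise far and $|\widehat\theta^l-\theta^c|_{i_l}\ge\delta/2$. Then (9) gives $|\widehat\theta^c-\theta^c|_i\le C\tau$, as required. The running time follows from the bound on $|\mathcal L|$ and $1/\tau\le C\sqrt n$. ∎

### A.2 Results in Section 4.2

#### A.2.1 Preliminary lemmas

Let $G$ be a graph on at most $p$ sites with degree at most $D$. Let $Q$ be an Ising measure on $G$ whose parameter has norm at most $\lambda$, and write $Q_S$ for $Q$ conditioned on a subcube $S$. Put
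$$\|f\|_Q=Q[|f|],\qquad \mathcal D_Q(f)=\max_i\|f^i-f\|_Q .$$
An *exponential sum of length $K$ and radius $\Lambda$* is a function $f=\sum_{c=1}^Ka_ce^{H_{\gamma^c}}$, where the $a_c$ are real and each $\gamma^c$ is supported on $G$ with $\|\gamma^c\|\le\Lambda$. Restriction to a subcube preserves length and radius. In this subsection $C$ depends only on $K,D,\lambda,m_0$.

Suppose that $S$ fixes exactly a site $i$ and its $G$-neighbours. Then
$$r_c=\exp\big(H_{\gamma^c}(x^i)-H_{\gamma^c}(x)\big)=\exp\big(-2x_i\gamma_i^c(x)\big)$$
is constant on $S$. For every real $r$,
$$(f^i-rf)|_S=\sum_{c=1}^Ka_c(r_c-r)\,e^{H_{\gamma^c}}|_S.\tag{10}$$
This is an exponential sum of the same radius. It has length $K-1$ when $r$ is one of the $r_c$.

By (F1), every function $g$ satisfies $\|g^i\|_Q\le e^{2\lambda}\|g\|_Q$ and $\|g|_S\|_{Q_S}\le\beta^{-D-1}\|g\|_Q$. As flips commute, we obtain
$$\|(f^i-rf)|_S\|_{Q_S}\le C(1+|r|)\|f\|_Q,\qquad \mathcal D_{Q_S}\big((f^i-rf)|_S\big)\le C(1+|r|)\,\mathcal D_Q(f).\tag{11}$$

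**Lemma A.1.** *An exponential sum of length $K\ge1$ and radius $1/p$ satisfies $\max|f|\le Cp^{K-1}\|f\|_Q$.*

*Proof.* All exponents satisfy $|H_{\gamma^c}|\le1$, which settles $K=1$. For $K\ge2$, put $g=e^{-H_{\gamma^1}}f$. Any two points of the cube are joined by at most $p$ flips, so
$$\max|g|\le\|g\|_Q+p\max_i\max|g^i-g|.$$
On a subcube $S$ as in (10), we have $|g^i-g|\le e\,|f^i-r_1f|$ with $r_1\le e^2$. The restriction $(f^i-r_1f)|_S$ has length $K-1$. By induction and (11), its maximum modulus is at most $Cp^{K-2}\|f\|_Q$. Since $e^{-1}|f|\le|g|\le e|f|$, the claim follows. ∎

**Lemma A.2.** *For any function $f$, real number $a$ and subcube $S$ of order at most $m_0$,*
$$\|f-a\|_Q\le C\big(\|f|_S-a\|_{Q_S}+\mathcal D_Q(f)\big).$$

*Proof.* Each of the at most $2^{m_0}$ subcubes fixing the same sites as $S$ is mapped onto $S$ by at most $m_0$ successive flips. Telescope $f$ along these flips. Each flip changes $Q$ by a factor of at most $e^{2\lambda}$. Each subcube therefore contributes at most $e^{2\lambda m_0}\big(\|f|_S-a\|_{Q_S}+m_0\mathcal D_Q(f)\big)$ to $\|f-a\|_Q$. ∎

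**Lemma A.3.** *An exponential sum of length $K$ and radius $2\lambda$ satisfies $\min_{a}\|f-a\|_Q\le Cp^K\mathcal D_Q(f)$.*

*Proof.* We use induction on $K$. The case $K=0$, where $f=0$, is trivial.

Suppose first that $\|\gamma^c\|\le1/p$ for all $c$. Apply Lemma A.1 to (10) with $r=1$, for every $i$ and $S$. This gives $\max|f^i-f|\le Cp^{K-1}\mathcal D_Q(f)$. The oscillation of $f$ is at most $p$ times this bound, which proves the claim.

Otherwise, there are $c$, $i$ and a subcube $S$ as in (10) on which $|\gamma_i^c(x)|>1/p$. Then $r=r_c$ satisfies
$$|1-r|\ge1-e^{-2/p}\ge1/p,\qquad r\le e^{4\lambda}.$$
The function $g=(f^i-rf)|_S$ has length $K-1$. By induction and (11), there is a real $a$ with $\|g-a\|_{Q_S}\le Cp^{K-1}\mathcal D_Q(f)$. Since
$$(1-r)f|_S=g-(f^i-f)|_S,$$
we obtain $\|f|_S-a/(1-r)\|_{Q_S}\le Cp^K\mathcal D_Q(f)$. Lemma A.2 with $m_0=D+1$ completes the induction. ∎

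#### A.2.2 Proof of Proposition 4.1

Let $f=\nu/Q$, and let $S$ be the subcube in the statement. Then $f|_S$ is an exponential sum of length $K$ and radius $2\lambda$. Its graph is the union of $K+1$ graphs and has degree at most $(K+1)d$. Moreover, $\mathcal D_{Q_S}(f|_S)\le\beta^{-m_0}\mathcal D_Q(f)$. Lemmas A.3 and A.2 give a real $a$ with
$$|\nu-aQ|_1=\|f-a\|_Q\le Cp^K\mathcal D_Q(f).$$
As $|\nu[1]-a|\le|\nu-aQ|_1$, we may replace $a$ by $\nu[1]$ at the cost of a factor $2$.

Write $t=\tanh\vartheta_i(y)$. Then $Q(x_i\mid y)=(1+x_it)/2$ and $(x_i-t)(1+x_it)=x_i(1-t^2)$, so
$$R_i\nu(y)=Q(y)\,\frac{1-t^2}{2}\,\big(f(+1,y)-f(-1,y)\big),$$
where $Q(y)$ is the marginal on the sites other than $i$. Since $1-t^2\ge\kappa$, we have $\|f^i-f\|_Q\le(2/\kappa)|R_i\nu|_1$, and the result follows. ∎

#### A.2.3 Proof of Proposition 4.2

For $K=1$ we have $|\nu|_1=|\nu[1]|$. For $K\ge2$, take $Q$ to be the first of the $K$ measures. By Proposition 4.1,
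$$|\nu|_1\le|\nu[1]|+Cp^K\max_i|R_i\nu|_1 .$$

Fix $i$, and let $S$ fix its at most $Kd$ neighbours in the union of the $K$ graphs. Since $R_iQ=0$, the restriction of $R_i\nu$ to $S$ is a linear combination of $K-1$ Ising measures on the remaining sites.

We have $(K-1)^2d+Kd+1\le K^2d$. So this restriction assigns mass of modulus at most $4|\nu|_{(K^2d)}$ to every subcube of order at most $(K-1)^2d$. Applying the induction hypothesis and summing over the at most $2^{Kd}$ choices of $S$ gives
$$|R_i\nu|_1\le Cp^{(K-1)^2}|\nu|_{(K^2d)}.$$
As $K+(K-1)^2\le K^2$, the claim follows. ∎

#### A.2.4 Proof of Proposition 4.3

Let $(\vartheta,F)$ be certified. We do not assume that $F$ isolates any component. Put $\nu=P^F/\widehat P[F]$, and let $Q$ be the law of $X_W$ under $P_\vartheta$ given $x_U=u$. Define $R_j$ relative to $Q$.

By (5) and $|\widehat P[F]|\ge\rho/2$, we have $|\widehat\nu_F-\nu|_{(m')}\le\tau$. Together with (6) and certification, this gives
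$$|\nu[1]-1|\le\tau,\qquad |R_j\nu|_{(m)}=\operatorname{def}_j(\nu,\vartheta)\le C\tau\quad\text{for all }j\in W.\tag{12}$$

Let $M$ be the set of free sites adjacent to $A$ in some true component, so that $|M|\le k^2d$. Once $x_B$ and $x_M$ are fixed, the conditional law of the remaining free sites under $P_l$ does not depend on $x_A$. On any subcube fixing $M$, therefore, $\nu$ is a linear combination of $k$ Ising measures.

Similarly, fix the sites of $M\setminus\{j\}$ and the free neighbours of $j$ under $\vartheta,\theta^1,\dots,\theta^k$. These are at most $3k^2d$ sites. On each resulting subcube, $R_j\nu$ is a linear combination of $k$ Ising measures. Apply Proposition 4.2 on each of these subcubes and sum. Since $3k^2d+k^2d\le m$, (12) yields
$$|R_j\nu|_1\le Cp^{k^2}\tau.$$
Proposition 4.1 and (12) now give
$$|\nu-Q|_1\le Cp^{k^2+k}\tau\le Cp^{2k^2}\tau.\tag{13}$$

By the definition of $\Omega_S$, we have $P_\vartheta(S)=P_\vartheta(x_U=u)\,Q[\Omega_S]$. Consequently,
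$$P_\vartheta(S)=Q[\Omega_S]/Q[\Omega].$$
Here $0\le\Omega_S\le\Omega\le C$ and $\Omega\ge1$, and each of these functions depends on at most $m'$ sites. By (13) and $|\widehat\nu_F-\nu|_{(m')}\le\tau$, replacing $Q$ by $\widehat\nu_F$ changes the numerator and the denominator by at most $Cp^{2k^2}\tau$. When this quantity is at most $1/2$, the stated bound on the ratio follows. ∎

#### A.2.5 Proof of Theorem 4.4

Here $\zeta_0=8^{-k-1}\beta^{k^2d}\tau^{k+1}$, so the condition on $n$ gives $\zeta_{n,p}\le\zeta_0$ once $C_3$ is large. For large $C_2$, Proposition 4.3 applies and $\tau\le1/k$. We work on $\mathcal E_{n,p}$.

Call $c$ *heavy* if $\pi_c\ge\tau$. At least one component is heavy. By Propositions 3.1(i) and 3.2, every heavy component has a certified pair $(\vartheta^c,F^c)$ with $\|\vartheta^c-\theta^c\|\le C_0\tau$.

Move the weight of the other components, which is at most $k\tau$ in total, to a heavy one, and call the resulting weights $\pi'$. By (F4),
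$$\Big|P-\sum_{c\text{ heavy}}\pi'_cP_{\vartheta^c}\Big|_1\le2k\tau+2pC_0\tau .$$
Together with Proposition 4.3 and $\mathcal E_{n,p}$, this shows that the minimum of (3) is at most $Cp^{2k^2}\tau$. Applying Proposition 4.3 to the minimising pairs then gives
$$|\widetilde P-P|_{(m)}\le Cp^{2k^2}\tau .$$

The difference $\widetilde P-P$ is a linear combination of $2k$ Ising measures, and $(2k)^2d\le m$. By Proposition 4.2,
$$|\widetilde P-P|_1\le Cp^{4k^2}\cdot p^{2k^2}\tau\le\epsilon$$
for $C_2$ large enough.

For the running time, the subcube frequencies are tabulated in time $np^{O(k^2d^2)}$. The list has $(p/\tau)^{O(k^2d^2)}$ elements, each computed in time of the same form. The final step solves $|\mathcal L|^k$ linear programs of fixed dimension with $p^{O(k^2d)}$ constraints. Substituting the value of $\tau$ gives the stated bound. ∎
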